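# Self-duality of double elliptic Macdonald operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply laced root system we construct a double elliptic analogue of the Baker–Akhiezer function of Etingof and Styrkas. It depends on two elliptic nomes $p,w$ and on four further parameters, and is defined by residue conditions in the variable $x$. We prove that it is symmetric under $(x,p)\leftrightarrow(\lambda,w)$.

In a limit it becomes a common eigenfunction of commuting difference operators in $x$, with elliptic coefficients and elliptic eigenvalues, and of the same operators in $\lambda$ with the nomes interchanged. For $A_{N-1}$ this gives a self-dual quantum double elliptic $N$-body system deforming the elliptic Ruijsenaars system. All series are formal in $p$ and $w$.

## 1. Introduction.

Let $R$ be an irreducible simply laced root system of rank $r$, with $(\alpha,\alpha)=2$, Weyl group $W$, root lattice $Q$ and weight lattice $P$. Let $\alpha_i$ and $\omega_i$ be the simple roots and fundamental weights, and let $\theta=\sum a_i\alpha_i$ be the highest root. For $x,\lambda\in Q\otimes\mathbb C$ put
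$$X^\beta=e^{2\pi i(\beta,x)},\qquad Y^\beta=e^{2\pi i(\beta,\lambda)},\qquad E=e^{-2\pi i(x,\lambda)/\hbar},\qquad q=e^{2\pi i\hbar}.$$
Let $T_\beta$ be the shift $x\mapsto x-\hbar\beta$, so that $T_\beta E=Y^\beta E$. By a *$\Psi$-function* we mean $E$ times a power series in
$$X^{\alpha_1},\dots,X^{\alpha_r},\ pX^{-\theta},\qquad Y^{\alpha_1},\dots,Y^{\alpha_r},\ wY^{-\theta}.$$
Here $p$ and $w$ are formal elliptic nomes for $x$ and $\lambda$. The step $q$ and the coupling $t$ are indeterminates.

For $p=w=0$, type $A$ and integer coupling, Etingof and Styrkas [ES] characterized the eigenfunction of the Macdonald operators by linear conditions on shifted root hyperplanes. They proved that it is symmetric in $x$ and $\lambda$. See [Cha] for other root systems, [Che] for Macdonald polynomials, and [NS] for arbitrary $t$.

The Macdonald system is thus self-dual, while its elliptic version [R] is not. Braden, Marshakov, Mironov and Morozov [BMMM] asked for a self-dual system which is elliptic in both variables. We construct one.

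**Theorem 1.1.** *There exist a $\Psi$-function $\Psi^{st}$ with constant term $1$, difference operators $H_1,\dots,H_r$, and series $\varepsilon_1,\dots,\varepsilon_r$, all defined over $\mathbb Q(q,t)$, with the following properties.*

1. *$\Psi^{st}(x,\lambda;p,w)=\Psi^{st}(\lambda,x;w,p)$.*
2. *$H_i(x;p,w)=\sum_{n\ge0}w^nH_{i,n}$, where each $H_{i,n}$ is a finite difference operator whose coefficients are elliptic functions of $x$ with nome $p$. The $H_i$ commute, are algebraically independent, and are invariant under the action (2-3) of $W$.*
3. *$\varepsilon_i(\lambda;p,w)=\sum_{n\ge0}p^n\varepsilon_{i,n}$, where each $\varepsilon_{i,n}$ is a $W$-invariant elliptic function of $\lambda$ with nome $w$. The leading terms are the ratios $m_{\Lambda_i}/m_{\Lambda_0}^{a_i}$ of the basic invariant theta functions.*
4. *We have*
$$H_i(x;p,w)\Psi^{st}=\varepsilon_i(\lambda;p,w)\Psi^{st},\qquad H_i(\lambda;w,p)\Psi^{st}=\varepsilon_i(x;w,p)\Psi^{st}.$$
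5. *$\Psi^{st}$ is a Bloch function in each variable: translating $x$ by a period multiplies it by a factor independent of $x$, and likewise for $\lambda$.*

For $R=A_{N-1}$ the operators $H_{i,0}$ are conjugate to the elliptic Ruijsenaars operators (Section 6).

We deduce Theorem 1.1 from a duality with two more parameters $\kappa,\kappa'$. In Section 3 we define a series $F$ by residue conditions in $x$, indexed by the toroidal roots $\alpha+m\delta+n\delta'$, together with a periodicity twisted by $\kappa'$. No condition in $\lambda$ is imposed. Let $G^x$ be the explicit product (2-2).

**Theorem 1.2.** *Up to a factor independent of $x$ and $\lambda$, the series $G^xF$ is invariant under the interchange*
$$\iota:\ (x,p,\kappa)\leftrightarrow(\lambda,w,\kappa').$$

The function $\Psi^{st}$ is obtained at $\kappa=\kappa'=1$, after removing poles from $\log F$.

Double elliptic Hamiltonians in type $A$ were proposed by Koroteev and Shakirov [KS], and their commutativity is proved in [Ko]. That system is distinguished from the self-dual one in [MM] and [Z], and [Z] lists the construction of a self-dual model for arbitrary $N$ as open. A manifest quantum duality is also the stated goal of [AKMM].

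For affine root systems and trigonometric coefficients, the relevant functions were introduced in [EK] and [Sh], and a duality was conjectured in [Sh]; see also [FOS] and [DK]. Our residue conditions descend from those of [ES] and [GKV]. The removal of poles is a limit of Nekrasov–Shatashvili type [NeS], used in the same way in [Sh] and [AKMM].

We do not prove convergence in $p$ and $w$, and we do not identify $F$ with an instanton partition function.

Section 2 fixes the notation. Section 3 constructs $F$ and factorizes it along each wall. Section 4 proves Theorem 1.2, and Section 5 proves Theorem 1.1. Section 6 treats type $A$. The Appendix checks the duality in low order for $\mathfrak{sl}_2$.

## 2. Toroidal roots and formal elliptic functions.

### Notation

Let $\mathbb k=\mathbb Q(q,t,\kappa,\kappa')$. Extend the form to $\mathbf Q=Q\oplus\mathbb Z\delta\oplus\mathbb Z\delta'$, with $\delta,\delta'$ in its kernel. A *root* is an element $g=\alpha+m\delta+n\delta'$ with $\alpha\in R$. Put
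$$X^\delta=p,\quad X^{\delta'}=\kappa,\qquad Y^\delta=T_\delta=\kappa',\quad Y^{\delta'}=T_{\delta'}=w.$$
The involution $\iota$ interchanges $\delta$ and $\delta'$.

An *alcove* is a component of the complement of the hyperplanes $(\alpha,y)\in\mathbb Z$ in $Q\otimes\mathbb R$. We use alcoves $A$ for the variable $x$ and alcoves $B$ for $\lambda$. The root $g$ is *$A$-positive* if $(\alpha,y)+m>0$ on $A$. It is *$B$-positive* if $(\alpha,y)+n>0$ on $B$.

To a pair $(A,B)$ corresponds the ring of power series in the $X^g$ with $g$ $A$-positive and the $Y^g$ with $g$ $B$-positive. The notation $X=0$ means that all these $X^g$, and hence $p$, are set to zero.

The reflections $s_g$ and the translations
$$\tau_\mu\beta=\beta+(\beta,\mu)\delta,\qquad \tau'_\mu\beta=\beta+(\beta,\mu)\delta'\qquad(\mu\in P)$$
act on $X^\beta,Y^\beta,T_\beta$ through $\beta$, and compatibly on alcoves. The $\tau_\mu$ fix every $B$, and the $\tau'_\mu$ fix every $A$.

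Unless it is said to vary, $B$ is the fundamental alcove. Its simple roots are $\alpha_0=\delta'-\theta,\alpha_1,\dots,\alpha_r$. Their reflections $s_i$ generate a group $W'$. Their nonnegative integer span $Q'_+$ defines an order on weights.

### Rank one

Put
$$b(z)=\frac{(1-z/t)(1-tz/q)}{(1-z)(1-z/q)}.$$
Then $b(0)=b(\infty)=1$ and $b(q/z)=b(z)$. Let $C(z)$ be the power series with $C(0)=1$ and $C(z)=b(z)C(z/q)$. The rational functions $b_n(z)=C(z)/C(q^{-n}z)$ satisfy
$$b_n(z)=b_n(q^n/z)=b_{-n}(1/z)^{-1}.\tag{2-1}$$
For $j\ge1$ let $\rho_j$ be the value of $(1-q^{-j}z)b_j(z)$ at $z=q^j$.

Let $\varphi(X,Y)$ be the unique power series with $\varphi(0,Y)=1$ and
$$\varphi(qX,Y)+Yb(X)\varphi(X/q,Y)=(1+Y)\varphi(X,Y).$$

**Lemma 2.1.**

(a) *$\varphi(X,Y)=\varphi(Y,X)$.*

(b) *The coefficient of $Y^n$ is rational in $X$, with only simple poles, at $X=q^j$, $j\ge1$. We have $\varphi(\infty,Y)=C(Y)$ and*
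$$(1-q^{-j}X)\varphi\big|_{X=q^j}=\rho_jY^j\varphi(q^{-j},Y).$$

(c) *The expansion of $\varphi\in\mathbb k(Y)[[X]]$ at $Y=\infty$ is $C(X)\varphi(1/X,1/Y)/C(1/Y)$. Here $\varphi(1/X,1/Y)\in\mathbb k(X)[[1/Y]]$ is expanded at $X=0$.*

*Proof.* Comparing coefficients in the difference equation gives
$$\varphi=\frac{(tY/q;q^{-1})_\infty}{(Y/q;q^{-1})_\infty}\;{}_2\phi_1(1/t,\,X/t;\,X/q;\,q^{-1},\,tY/q).$$
Heine's transformation [GR, (1.4.1)] turns this into $\varphi(Y,X)$ with $t$ replaced by $q/t$. This replacement does not change $b$, which proves (a).

The formula also gives the poles and the value at infinity. The pole of the difference equation at $X=1$ gives the residue formula for $j=1$. The equation at $X=q^{j}$ and $X=q^{-j}$ then gives it for $j+1$.

In (c), both sides solve the difference equation in $\mathbb k((1/Y))[[X]]$ and equal $1$ at $X=0$. Such a solution is unique. ∎

### Products and the twisted action

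For any alcoves $A,B$ put
$$G^x_{A,B}=\prod_{\substack{g\ A\text{-positive}\\ g\ B\text{-negative}}}C(X^g),\qquad 
G^\lambda_{A,B}=\prod_{\substack{g\ B\text{-positive}\\ g\ A\text{-negative}}}C(Y^g).\tag{2-2}$$
In the logarithms of these products, every series $\sum_{n\le n_0}\kappa^{nl}$ means $\kappa^{n_0l}/(1-\kappa^{-l})$, and similarly for $\kappa'$. The products are covariant under reflections and translations, and $\iota$ interchanges them. We omit the subscripts for the fundamental alcoves.

For $\sigma\in W'$ put $C_\sigma=G^x_{A,\sigma B}/G^x_{A,B}$. Define an action of $W'$ on difference operators by
$$\sigma\circ D=C_\sigma\,\sigma(D)\,C_\sigma^{-1}.\tag{2-3}$$
It does not depend on $A$, since
$$s_i\circ T_\nu=\prod_{m\in\mathbb Z}b_{-(\alpha_i,\nu)}(X^{\alpha_i+m\delta})\;T_{s_i\nu}.$$

### Formal elliptic functions

Let $\vartheta(z;p)=(z;p)_\infty(p/z;p)_\infty$. A *denominator* is a finite product $\Delta$ of factors $\vartheta(cX^\alpha;p)$, with $\alpha\in R$ and $c\in q^{\mathbb Z}\kappa^{\mathbb Z}$.

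Let $\mathcal O_A$ be the ring of power series in the $A$-positive $X^g$. Let $\mathcal E$ be the ring of families $u=(u_A)$, $u_A\in\mathcal O_A$, such that for some denominator $\Delta$ the formal series $\Delta u_A$ does not depend on $A$. Thus $u$ is a formal meromorphic function of $x$, and the $u_A$ are its expansions. It is *elliptic* if $\tau_\mu u=u$ for all $\mu\in P$. We write $\mathcal E'=\iota\mathcal E$.

Let $Z$ be a face of an alcove $A$. Let $\mathbf R_Z$ be the set of roots with $(\alpha,y)+m=0$ on $Z$. Let $\mathcal O_Z$ be the ring of power series in the $X^g$ for the walls $g$ of $A$ not containing $Z$, with coefficients Laurent polynomials in the $X^g$, $g\in\mathbf R_Z$. It does not depend on $A$.

Every $u\in\mathcal E$ has an *expansion on $Z$*. This is an element of $\mathcal O_Z$ divided by finitely many factors $1-q^jX^g$ with $g\in\mathbf R_Z$.

Faces of codimension one are called *facets*. A family $(u_A)$ lies in $\mathcal E$ if the two series adjacent to each facet come from one such fraction, and all the poles are bounded by one denominator.

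If $u\in\mathcal E$ has no poles, then $u_A$ is independent of $A$ and lies in every $\mathcal O_A$. Hence
$$u\in\mathcal E\text{ has no poles}\ \Longrightarrow\ u\in\mathbb k[[p]].\tag{2-4}$$

## 3. Residue conditions, the $\Psi$-function and its properties.

We consider operators $D=\sum D_\nu T_\nu$ with $\nu\in P+\mathbb Z\delta'$, supported in finitely many cones $\nu_0+Q'_+$. We identify a series $F=\sum u_\nu Y^\nu$ with the operator $U=\sum u_\nu T_\nu$, so that $UE=EF$.

Let $g$ be $B$-positive and $j\ge1$. On the hypersurface $X^g=q^j$ the shift $T_{jg}$ acts on functions as $s_g$. For a root $g'$ put $\pi(g')=b_{j(g',g)}(X^{g'})$. By (2-1), on this hypersurface
$$\pi(-g')=\pi(s_gg')=\pi(g')^{-1}.$$
Define
$$\rho_{g,j}=\rho_j\prod\pi(g'),$$
where the product is over the unordered pairs $\{g',-s_gg'\}$ of $B$-positive roots with $g'\ne g$. There are finitely many such $g'$ modulo $\delta$. The product converges on every face, since $b(0)=b(\infty)=1$.

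**Definition.** An operator $U$ satisfies the *residue conditions* if its coefficients have only simple poles, on the hypersurfaces $X^g=q^j$ with $g$ $B$-positive and $j\ge1$, and
$$(1-q^{-j}X^g)\,U\big|_{X^g=q^j}=\rho_{g,j}\,(T_{jg}U)\big|_{X^g=q^j}.\tag{3-1}$$
The restriction is applied to the left coefficients, expanded on any facet $Z$ with $g\in\mathbf R_Z$. The *dual conditions* are obtained by applying $\iota$.

The solutions form a right module over the operators with regular coefficients, and the lowest coefficients of a solution are regular. The relations for $\pi$ give the following rule.

(3-2) *If a root $g'\ne\pm g$ changes from negative to positive, then $\rho_{g,j}$ is multiplied by $\pi(g')$.*

For a face $Z$ of $A$, let $G_Z$ be the product of the factors of $G^x_{A,B}$ with $g\notin\mathbf R_Z$. It is a unit of $\mathcal O_Z$. Let $\rho^Z_{g,j}$ be defined like $\rho_{g,j}$, using only $g'\in\mathbf R_Z$.

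**Lemma 3.1.** *For $g\in\mathbf R_Z$, an operator $U$ satisfies (3-1) if and only if $G_ZU$ satisfies (3-1) with $\rho^Z_{g,j}$ in place of $\rho_{g,j}$.*

*Proof.* We must show that $T_{jg}G_ZT_{jg}^{-1}/G_Z=\rho_{g,j}/\rho^Z_{g,j}$ on $X^g=q^j$.

The reflection $s_g$ permutes the $A$-positive roots outside $\mathbf R_Z$. Each of these roots which is $B$-negative contributes $\pi(g')^{-1}$ to the left side. So a pair $\{g',s_gg'\}$ contributes $1$ if its members have the same $B$-sign. It contributes $\pi(g')$ if only $g'$ is $B$-positive. This is the right side. ∎

**Proposition 3.2.** *There is a unique solution $\tilde F=\sum_{\beta\in Q'_+}u_\beta Y^\beta$ of the residue conditions with $u_0=1$ and $u_\beta\in\mathcal E$, such that $\log\tilde F$ has no terms $p^mY^\beta$ in the fundamental alcove.*

*Its coefficients lie in $\mathbb Q(q,t,\kappa)[\kappa'^{\pm1}]$. Every solution supported in $Q'_+$ is $\tilde F$ times an element of $\mathbb k[[p]][[Y]]$.*

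*Proof.* Uniqueness and the last statement follow from (2-4), applied to lowest coefficients.

For existence we use induction on $\beta$. The conditions prescribe the residues of $u_\beta$ in terms of the $u_{\beta-jg}$. So the poles are bounded by one denominator.

*Step 1. The conditions for $u_\beta$ can be solved on each face $Z$ of codimension two.*

By Lemma 3.1 we may use $\rho^Z$. The residues are then prescribed along curves in the two-dimensional torus with coordinates $X^g$, $g\in\mathbf R_Z$. The torus is affine, so it suffices to solve the problem near each point $z$, over $\bar{\mathbb k}$.

Let $R_0=\{g\in\mathbf R_Z: X^g(z)\in q^{\mathbb Z}\}$. Since $\kappa$ is generic, this is a finite root system. If its rank is less than two, the prescribed residue is regular at $z$ and there is nothing to prove.

Otherwise $R_0$ is $A_2$ or $A_1\times A_1$, and $X^g(z)\in q^{\mathbb Z}\kappa^{\mathbb Z}$ for all $g\in\mathbf R_Z$. Let $W_0$ be its Weyl group and $R_0^+$ its set of $B$-positive roots. Choose a rational weight $a_0$ with $X^g(z)=q^{(g,a_0)}$ for $g\in R_0$, and put $\ell_g=1-q^{-(g,a_0)}X^g$.

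Write $U=\sum T_af_a$, with the coefficients on the right. Near $z$ the conditions connect only indices in one coset of $\mathbb ZR_0$, which we lift to $\mathbf Q$. They allow a simple pole of $f_a$ on $\ell_g=0$ exactly when $j=(g,a+a_0)>0$, and they require there
$$\ell_gf_a=\rho^Z_{g,j}(q^aX)\,f_{a-jg}.$$

Put $e(u)=t^{-1/2}(1-tu)/(1-u)$, so that $b(u)=e(u/q)e(1/u)$. Define $e_n$ for $n\in\mathbb Z$ by $e_1=e$ and $e_{n+n'}(u)=e_n(u)e_{n'}(q^nu)$. Choose a finite $W_0$-stable set $\Sigma=-\Sigma\subset\mathbf R_Z$ containing all roots of $\mathbf R_Z$ whose $B$-sign is changed by a reflection in $W_0$. Put
$$\gamma_a=\prod_{g\in R_0^+,\ (g,a_0)>0}\ell_g\ \prod_{g\in\Sigma,\ B\text{-positive}}e_{(g,a)}(X^g)^{-1}.$$
Up to a unit, $\gamma_a$ is the product of the $\ell_g$ with $g\in R_0^+$ and $(g,a+a_0)>0$.

On $\ell_g=0$ we have $\ell_g\gamma_{a-jg}/\gamma_a=\rho^Z_{g,j}(q^aX)$. Indeed, two positive roots $g',s_gg'$ give factors which cancel. Two positive roots $g',-s_gg'$ give $\pi(g')$. The root $g$ itself gives $\rho_j$.

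So the conditions say that all $\gamma_af_a$ are regular and that
$$\gamma_af_a\equiv\gamma_{a-jg}f_{a-jg}\pmod{\ell_g}.$$
Here $a+a_0$ and $a-jg+a_0$ differ by the reflection $s_g$.

We use the following property of equivariant Schubert classes [Ku, Ch. 11]. For each weight $c$ there are polynomials $\xi^c_a$, $a\in W_0c$, such that

- $\xi^c_a\equiv\xi^c_{s_ga}\pmod g$ for all $g\in R_0$;
- $\xi_a^c=0$ unless $a-c\in\mathbb Z_+R_0^+$;
- $\xi^c_c$ is the product of the $g\in R_0^+$ with $(g,c)>0$.

In logarithmic coordinates at $z$, the function $\ell_g$ is a unit times the linear form $g$. Dividing the Schubert classes by the $\gamma_a$, we get for each index $c$ a local solution $v^c$, supported on $a\ge c$, with $v^c_c=1$.

By successive subtraction, the known $f_a$, $a<\beta$, agree with a combination of the $v^c$ with regular coefficients. The $\beta$-component of this combination is the required local solution.

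*Step 2. Gluing.*

On a facet between $A$ and $A'$ the conditions are solved by partial fractions. The difference $J(A,A')$ of the two expansions of a solution depends only on the residues. It involves only monomials $X^\gamma$, $\gamma\in Q\oplus\mathbb Z\delta$, for which the affine function $\gamma$ is nonnegative on the facet.

By Step 1, the sum of the jumps $J$ around any face of codimension two is zero. Hence there are formal series $u_A$ with $u_A-u_{A'}=J(A,A')$, unique up to a common summand.

Fix $\gamma$. The alcoves meeting the convex set $\{\gamma<0\}$ are connected through facets meeting this set. So the coefficient of $X^\gamma$ in $u_A$ is the same for all these alcoves, and we make it zero. This fixes all coefficients except those of $p^m$, $m\ge0$. These are fixed by the normalization.

Now $u_A\in\mathcal O_A$, and $(u_A)$ is an element of $\mathcal E$ with the required residues. The parameter $\kappa'$ has entered only through $T_\delta$, so the coefficients are Laurent polynomials in it. ∎

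### Symmetry along a wall

Fix $i\in\{0,\dots,r\}$ and put $s=s_i$. For a series or operator supported in $Q'_+$, the superscript $(i)$ denotes its part supported on $\mathbb Z_+\alpha_i$. If $U$ is a solution, then $U^{(i)}$ satisfies (3-1) for $g\in\alpha_i+\mathbb Z\delta$ and has no other poles.

Let $U$ be a solution with lowest term $1$. Call an operator *admissible* if it has the form $UfU^{-1}$ or $Uf(U^{(i)})^{-1}$, where $f$ has coefficients in $\mathbb k[[p]]$.

For a facet $Z$ and a $B$-positive root $g\in\mathbf R_Z$, consider the *local solutions at $g$*. These are operators which satisfy the residue conditions along $X^g\in q^{\mathbb Z}$, poles elsewhere being allowed. They are the products of $U$ with operators regular along $X^g\in q^{\mathbb Z}$.

An admissible operator of the first kind preserves the local solutions at every $g$. One of the second kind does so for $g\in\alpha_i+\mathbb Z\delta$. For the other $g$ it maps regular operators to local solutions.

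**Lemma 3.3.** *Let $D$ be admissible and $(\alpha_i,\nu)\ge0$. Suppose that $D$ and $s\circ D$ agree at all weights $\nu'$ with $\nu'<\nu$ and $s\nu'<\nu$. Suppose that the terms of $D$ of weight $\le\nu$ are invariant under all $\tau_\mu$, except that for $\nu\in\mathbb Z\delta'$ the coefficient $D_\nu$ may change by elements of $\mathbb k[[p]]$. Then*
$$\psi=D_\nu-(s\circ D)_\nu\in\mathbb k[[p]].$$
*If $(\alpha_i,\nu)=0$, then $\psi=0$.*

*Proof.* The formula for $s\circ T_\nu$ shows that $\psi\in\mathcal E$. If $(\alpha_i,\nu)=0$ then $s\psi=-\psi$. So by (2-4) it suffices to show that $\psi$ is regular along $X^g\in q^{\mathbb Z}$ for every $B$-positive $g$.

The conditions at $g$ connect only weights in one string $\nu+\mathbb Zg$. Hence the part of $D$ on one string has the same mapping property at $g$ as $D$. Any operator with this property has a regular lowest coefficient.

*Case 1: $g\notin\alpha_i+\mathbb Z\delta$.* Then $sg$ is $B$-positive. By (3-2), the map $s\,\circ$ takes local solutions at $sg$ to local solutions at $g$, string by string. It also preserves regularity there.

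So the parts of $D$ and $s\circ D$ on $\nu+\mathbb Zg$ both have the mapping property at $g$. By hypothesis they agree below $\nu$. Hence $\psi$ is regular.

*Case 2: $g=\alpha_i+m\delta$.* The reflection $s_g$ is $s$ followed by a translation $\tau_\mu$. By periodicity we may use $s_g$ in place of $s$, which changes $\psi$ at most by an element of $\mathbb k[[p]]$.

Conjugate by the product of the factors of $G_Z$ with roots in $-\alpha_i+\mathbb Z\delta$. As in Lemma 3.1, this turns $\rho_{g,j}$ into $\rho_j$. It turns the twisted action into $D\mapsto C(X^g)s_g(D)C(X^g)^{-1}$.

Adjoin square roots. The following operators are invariant and preserve the local solutions:

- multiplication by regular $s_g$-invariant functions;
- the $T_\beta$ with $(\beta,g)=0$;
- $\mathcal L=T_{-g/2}+b(X^g)T_{g/2}$.

For $\mathcal L$ this follows from Lemma 2.1(b) and the identity $\mathcal L\,\varphi(X^g,T_g)=\varphi(X^g,T_g)(T_{-g/2}+T_{g/2})$.

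Regular functions form a module over the invariant ones with basis $1,X^{g/2}$. The commutator of $\mathcal L$ with $X^{g/2}+X^{-g/2}$ has lowest coefficient $(q^{1/2}-1)X^{g/2}+(q^{-1/2}-1)X^{-g/2}$, which forms another basis together with $1$.

So the operators listed generate invariant operators with any prescribed lowest term $aT_{\nu'}$. Here either $(g,\nu')<0$ and $a$ is regular, or $(g,\nu')=0$ and $a$ is regular and invariant.

Subtract such operators from $D$ to remove successively the terms $\nu'<\nu$ of the string with $(g,\nu')\le0$. By the symmetry hypothesis the remainder vanishes below $\nu$. So its coefficient at $\nu$ is regular.

If $(g,\nu)>0$, this coefficient is $\psi$. If $(g,\nu)=0$, then $\psi$ is this coefficient minus its reflection. ∎

**Theorem 3.4.** *There is a solution $F=\sum u_\beta Y^\beta$ of the residue conditions with $u_0=1$ and $\tau_\mu F=F$ for all $\mu\in P$. Any solution supported in $Q'_+$ and invariant under the $\tau_\mu$, $\mu\in Q$, is $F$ times a series in $p,w$.*

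*For each $i$, the operator $U$ corresponding to $F$ factorizes as*
$$U=V_i\,U^{(i)},\qquad s_i\circ V_i=V_i.\tag{3-3}$$
*In particular $V_i$ has finitely many terms on each $\alpha_i$-string.*

*Proof.* By Proposition 3.2, $\tau_\mu\tilde F=\tilde FM_\mu$ with $M_\mu$ independent of $x$. The series $\log M_\mu$ form a cocycle of $P$. So for $\beta\notin\mathbb Z\delta'$ the coefficient of $Y^\beta$ in $\log M_\mu$ equals $(1-\kappa'^{(\beta,\mu)})h_\beta$ for some $h_\beta\in\mathbb k[[p]]$. Put
$$F=\tilde F\exp\sum_{\beta\notin\mathbb Z\delta'}h_\beta Y^\beta.\tag{3-4}$$
Then $\tau_\mu F=e^{\eta(\mu)}F$, where $\eta(\mu)=\sum_{n\ge1}\eta_n(\mu)w^n$ is additive in $\mu$. The operator $V_i=U(U^{(i)})^{-1}$ has the same multiplier.

We prove by induction on the height of $\nu$ that $V_i$ and $s_i\circ V_i$ agree at $\nu$ whenever $(\alpha_i,\nu)\ge0$, and that $\eta_n=0$ if $\nu=n\delta'$. Lemma 3.3 applies at each step.

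If $\nu\notin\mathbb Z\delta'$, then $\psi\in\mathbb k[[p]]$ and $\psi T_\nu$ is invariant under the $\tau_\mu$. So $\psi=0$.

If $\nu=n\delta'$, then $\psi=0$ by the lemma. Hence the increment $\eta_n(\mu)$ of $(V_i)_\nu$ under $\tau_\mu$ is $s_i$-invariant as a function of $\mu$. This holds for all $i$, so $\eta_n=0$.

The uniqueness statement follows from Proposition 3.2. ∎

By uniqueness, $F^{(i)}$ is always the same function of $X^{\alpha_i},Y^{\alpha_i},p,\kappa'$, namely the one obtained for $R=A_1$. We call it the *wall function*. Put
$$h_A^{\pm}=\prod_{g\in\pm\alpha_i+\mathbb Z\delta,\ \ A\text{-negative}}C(Y^g).$$

**Proposition 3.5.** *After multiplying $F$ by a series in $w$, we have $F_A|_{X=0}=G^\lambda_{A,B}$ for all $A$.*

*Proof.* Consider first the wall function, on the facet where the finite part of $\alpha_i$ vanishes. Modulo $p$ its coefficients are rational in $X^{\alpha_i}$ and bounded at $0$ and $\infty$. They satisfy the conditions of Lemma 2.1(b). Hence
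$$F^{(i)}\equiv h(Y^{\alpha_i})\,\varphi(X^{\alpha_i},Y^{\alpha_i})\pmod p.\tag{3-5}$$
The values at $0$ and $\infty$ are $h$ and $hC$. Periodicity gives $h(\kappa'Y)=h(Y)C(Y)$, so $h(Y)=\prod_{m<0}C(\kappa'^mY)$. Using periodicity again, $F^{(i)}_A|_{X=0}=h_A^+$ for all $A$.

By (3-3), the family $v_A=F_A|_{X=0}/h_A^+$ satisfies $s_iv_A=v_{s_iA}$, because the factors $b$ equal $1$ at $X=0$. The family $G^\lambda_{A,B}/h_A^+$ has the same property.

So the ratios $r_A=F_A|_{X=0}/G^\lambda_{A,B}$ satisfy $s_ir_A=r_{s_iA}$ for all $i$. The union of their supports is a $W'$-stable subset of $Q'_+$, and therefore lies in $\mathbb Z\delta'$. Thus each $r_A$ is a series in $w$. The $s_i$ and $\tau_\mu$ act transitively on the alcoves $A$, so $r_A$ is independent of $A$. ∎

## 4. Duality.

In this section $F$ is normalized as in Proposition 3.5, and $B$ varies. For $\sigma\in W'$ and the fundamental alcove $B_0$, let $F_{A,\sigma B_0}$ be the expansion of $\sigma F$ in $A$. Put
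$$\Phi_{A,B}=G^x_{A,B}\,F_{A,B}\,/\,G^\lambda_{A,B}.$$
This series equals $1$ at $X=0$.

We shall show that for fixed $A$ the $\Phi_{A,B}$ are the expansions of one function of $\lambda$. The argument rests on the following property of the wall function. Let $Z'$ be the facet of $B_0$ on which $\alpha_i$ vanishes.

**(D)** *The series $F_A^{(i)}/h_A^+$ is a power series in $X$ whose coefficients are rational in $Y^{\alpha_i}$. It satisfies the dual conditions on $Z'$, with the coefficients $\rho^{Z'}$. Its expansion at $Y^{\alpha_i}=\infty$ is $C_{s_i}\cdot(s_iF^{(i)})_A/h^-_A$.*

**Lemma 4.1.** *Suppose that (D) holds for all $A$. Then for each $A$, the family $\Phi_A=(\Phi_{A,B})$ is a power series in $X$ with coefficients in $\mathcal E'$. It satisfies the dual conditions and is invariant under the $\tau'_\mu$, $\mu\in Q$.*

*If $R=A_1$ and (D) holds modulo $p$ for the two alcoves adjacent to the origin, then the conclusion holds modulo $p$ for these alcoves.*

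In the last statement, "modulo $p$" means that we keep only the powers of $X^{\pm\alpha_1}$.

*Proof.* By covariance it suffices to study the facet $Z'$ between $B=B_0$ and $s_iB$.

Let $v$ be the product of the factors of $G^\lambda_{A,B}$ whose roots do not vanish on $Z'$. Then $G^\lambda_{A,B}=vh^+_A$ and $G^\lambda_{A,s_iB}=vh_A^-$. Operators in $x$ commute with functions of $\lambda$, so (3-3) gives
$$E\,\Phi_{A,B}=v^{-1}\,G^x_{A,B}\;V_i\big(E\,F_A^{(i)}/h^+_A\big).$$
The operator $V_i$ has finite $\alpha_i$-strings. So the right side is defined on the facet $Z'$.

After multiplication by $E$, the dual conditions relate a residue in $\lambda$ to a value at a shifted $\lambda$, with a coefficient independent of $x$. Such conditions are preserved by operators in $x$. By (D), $v\Phi_{A,B}$ therefore satisfies the dual conditions with the coefficients $\rho^{Z'}$. By the dual of Lemma 3.1, $\Phi_{A,B}$ satisfies the full dual conditions on $Z'$.

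Now expand on the other side of $Z'$. The invariance of $V_i$ means that $V_iC_{s_i}=C_{s_i}s_i(V_i)$. So (D) gives the expansion
$$v^{-1}G^x_{A,B}\,C_{s_i}\,s_i(V_i)\big(E\,(s_iF^{(i)})_A/h_A^-\big)=E\,\Phi_{A,s_iB}.$$
Thus the series agree across every facet.

By the residue formula, the coefficient of $X^\beta$ has a pole at $Y^g=q^j$ only if $\beta-jg$ is, modulo $\delta'$, a sum of $A$-positive roots. Hence its poles are bounded by one denominator, and it lies in $\mathcal E'$.

For $\mu\in Q$ the translation $\tau'_\mu$ lies in $W'$ and fixes $A$. So it preserves $\Phi_A$.

For $R=A_1$ the group $W'$ preserves the pair of alcoves adjacent to the origin. Every step above is then valid modulo $p$. ∎

**Proposition 4.2.** *Property (D) holds for all $A$.*

*Proof.* The wall function does not depend on $R$, so let $R=A_1$.

By (3-5) and Lemma 2.1, (D) holds modulo $p$ for the alcove adjacent to the origin on which $\alpha_i$ is positive. Here we use $h^-_A=h(Y^{-\alpha_i})C(Y^{-\alpha_i})$. Applying the finite reflection gives (D) modulo $p$ for the other alcove adjacent to the origin.

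By Lemma 4.1, $\Phi_A$ modulo $p$ is then a periodic solution of the dual conditions, for each of these two alcoves. By uniqueness it equals $\iota F^{(1)}$ or $\iota(s_1F^{(1)})$, respectively.

Apply $\iota$ to these two identities, and write $F'=\iota F$. For every $A$ we obtain
$$F^{(1)}_A/h_A^+\equiv F'_{A,B_0}/G^x_{A,B_0},\qquad (s_1F^{(1)})_A/h_A^-\equiv F'_{A,s_1B_0}/G^x_{A,s_1B_0}\pmod w .$$

By construction, $F'_{A,B_0}$ and $F'_{A,s_1B_0}$ are the two expansions of one solution of the dual conditions. Modulo $w$, the coefficients of this solution on $Z'$ are rational in $Y^{\alpha_1}$, and $\rho\equiv\rho^{Z'}$. Since $G^x_{A,s_1B_0}/G^x_{A,B_0}=C_{s_1}$, this is (D). ∎

*Proof of Theorem 1.2.* Take both alcoves fundamental. By Lemma 4.1, Proposition 4.2 and the dual of Theorem 3.4, we have $G^xF/G^\lambda=c(p,w)\,\iota F$ for some series $c$. This is the identity $G^xF=c\,\iota(G^xF)$. ∎

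Let $\mathcal F$ be obtained from $F/G^\lambda$ by deleting from its logarithm the terms that depend only on $p,w$. The theorem says that
$$\iota\mathcal F=\mathcal F.\tag{4-1}$$

## 5. Existence of difference operators.

### The stationary limit

Write $\log\mathcal F=\sum c_{\beta\beta'}X^\beta Y^{\beta'}$, with $\beta\in Q\oplus\mathbb Z\delta$ and $\beta'\in Q\oplus\mathbb Z\delta'$. The series $\mathcal F$ and $\tilde F$ differ by a factor independent of $x$. Hence
$$\log\tilde F=\sum_{\beta\notin\mathbb Z\delta}c_{\beta\beta'}X^\beta Y^{\beta'}.\tag{5-1}$$

By Proposition 3.2, $c_{\beta\beta'}$ is a Laurent polynomial in $\kappa'$ if $\beta\notin\mathbb Z\delta$. By (3-4) and (2-2), it has at most a simple pole at $\kappa'=1$ if $\beta\in\mathbb Z\delta$.

The duality (4-1) gives the same statements in $\kappa$. Thus $c_{\beta\beta'}$ is a Laurent polynomial in $\kappa$ if $\beta'\notin\mathbb Z\delta'$, and has at most a simple pole at $\kappa=1$ otherwise.

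Let $c^{st}_{\beta\beta'}$ be the constant term of the Laurent expansion of $c_{\beta\beta'}$ in $\kappa-1$ and $\kappa'-1$. Define
$$\Psi^{st}=E\exp\sum c^{st}_{\beta\beta'}X^\beta Y^{\beta'}.$$
Part 1 of Theorem 1.1 follows from (4-1).

Let $\mathcal W$ be the residue of (5-1) at $\kappa=1$. It is a series in $w$ with coefficients in $\mathcal E$, and it does not involve $\lambda$. These coefficients are elliptic, because $\eta=0$ in the proof of Theorem 3.4. Put
$$\Gamma=\exp\big(\mathcal W/(\kappa-1)\big).$$
Then $\Gamma^{-1}\tilde F$ is regular at $\kappa=1$.

Up to a factor independent of $x$, the series $\Psi^{st}/E$ is the value of $\Gamma^{-1}\tilde F$ at $\kappa=\kappa'=1$. Since $\tau_\mu\tilde F=\tilde FM_\mu$, this proves part 5 for $x$. Part 1 then gives it for $\lambda$.

**Lemma 5.1.** *The series $\mathcal W$ is $W$-invariant, and $\Gamma/s_i\Gamma$ is regular at $\kappa=1$ for all $i=0,\dots,r$.*

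*Proof.* Take $\kappa'$ generic and $F$ as in (3-4). The $h_\beta$ are regular at $\kappa=1$, because the coefficients of $Y^\beta$ in (5-1) are regular for $\beta\notin\mathbb Z\delta'$. So $\Gamma^{-1}V_i$ is regular at $\kappa=1$.

For $i\ne0$, applying $s_i\circ$ shows that $(s_i\Gamma)^{-1}V_i$ is regular too. Hence $\Gamma/s_i\Gamma$ is regular, which forces $s_i\mathcal W=\mathcal W$. Finally, $s_0\mathcal W\equiv s_\theta\mathcal W=\mathcal W$ modulo $\kappa-1$. ∎

### The eigenvalues

From now on $\kappa'=1$ and $\mathbb k=\mathbb Q(q,t,\kappa)$. Let $\tilde U$ be the operator corresponding to $\tilde F$. For a series $f=\sum f_\nu Y^\nu$ with $f_\nu\in\mathbb k[[p]]$, put
$$D_f=\tilde Uf(T)\tilde U^{-1}.$$
These operators commute and are admissible. They have elliptic coefficients, because $M_\mu$ commutes with $f(T)$.

Let $\mathcal P_i$ be the ring of those $f$ for which $s_i\circ D_f=D_f$.

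If $(\alpha_i,\beta)=0$, then $Y^\beta\in\mathcal P_i$. Indeed, for generic $\kappa'$ the operator $\tilde UT_\beta\tilde U^{-1}=V_iT_\beta V_i^{-1}$ is invariant, and we may put $\kappa'=1$.

Let $\Lambda_0$ and $\Lambda_i=\omega_i+a_i\Lambda_0$ be the fundamental weights of $W'$, of levels $a_0=1$ and $a_i$. For a dominant weight $\Lambda$ of level $m>0$, put
$$m_\Lambda=\sum_{\nu\in W'\Lambda}Y^{-\nu}.$$
Up to the formal factor $Y^{-m\Lambda_0}$, this is a $W$-invariant theta function of $\lambda$, of level $m$ and nome $w$.

**Proposition 5.2.** *For each such $\Lambda$ there is a series $f_\Lambda=Y^{-\Lambda}+\cdots$, supported in $-\Lambda+Q'_+$, with the following properties.*

(a) *$Y^{\Lambda'}f_\Lambda\in\mathcal P_i$ for every weight $\Lambda'$ of level $m$ with $(\Lambda',\alpha_i)=0$.*

(b) *$f_\Lambda$ is regular at $\kappa=1$.*

(c) *$f_\Lambda=m_\Lambda+\sum_{n\ge1}p^n\Theta_n/\Delta_n$. Here $\Theta_n$ and $\Delta_n$ are $W'$-invariant theta series, and $\Delta_n$ is independent of $\kappa$.*

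*Proof.* (a) In the simply laced affine diagrams, the numbers $a_l$ remain coprime after deleting one node, or two nodes if $r\ge2$. So an integral weight $\Lambda'$ of level $m$ can be chosen orthogonal to one given simple root, or to two if $r\ge2$.

Put $D=D_{Y^{\Lambda'}f}$. For $(\alpha_i,\nu)\ge0$, let $\psi_i(\nu)$ be the coefficient of $D-s_i\circ D$ at $\nu+\Lambda'$. We choose $f_\nu$ by induction on the height of $\nu+\Lambda$, so that all these defects vanish.

Suppose they vanish at smaller heights. Changing $\Lambda'$ multiplies $D$ by an invariant operator with lowest term $T_\beta$, where $(\beta,\alpha_i)=0$. So $\psi_i(\nu)$ is independent of $\Lambda'$.

By Lemma 3.3, $\psi_i(\nu)\in\mathbb k[[p]]$, and it vanishes if $(\alpha_i,\nu)=0$. If $\nu\ne-\Lambda$ is antidominant, put $f_\nu=0$. If $(\alpha_i,\nu)>0$, exactly one value of $f_\nu$ makes $\psi_i(\nu)=0$.

This value does not depend on $i$. Suppose that also $(\alpha_j,\nu)>0$. Then $r\ge2$, because $\nu$ has negative level. Take $\Lambda'$ orthogonal to both $\alpha_i$ and $\alpha_j$. By induction, both $s_i\circ D$ and $s_j\circ D$ agree at $\nu+\Lambda'$ with $\sigma\circ D$, where $\sigma$ is the longest element of $\langle s_i,s_j\rangle$.

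(b) Put $\Gamma_i=(\Gamma\cdot s_i\Gamma)^{1/2}$. It is $s_i$-invariant, and $\Gamma_i^{-1}\tilde U$ is regular at $\kappa=1$ by Lemma 5.1.

Assume that the coefficients of $f$ of smaller height are regular, and let $(\alpha_i,\nu)>0$. The coefficient of $\Gamma_i^{-1}D\Gamma_i$ at $\nu+\Lambda'$ is $f_\nu$ plus regular terms. By invariance it is also determined by the coefficient at $s_i\nu+\Lambda'$, which is regular. So $f_\nu$ is regular.

(c) Let $A$ be fundamental, and let $\kappa'$ be generic for the moment. Delete from $\log\Phi_A$ the terms $X^\beta$ with $\beta\in\mathbb Z\delta$, and call the exponential of the result $\tilde\Phi$. It is a power series in $X$ with coefficients in $\mathcal E'$.

Its expansion in an alcove $B$ is $G^x_{A,B}$ times the solution of the conditions for $B$, normalized in $A$ as in Proposition 3.2. So we may put $\kappa'=1$ in $\tilde\Phi$.

Let $f=Y^{\Lambda'}f_\Lambda\in\mathcal P_i$ and $D'=G^xD_f(G^x)^{-1}$. In $B_0$ we have $D'(E\tilde\Phi)=f\,E\tilde\Phi$. Since $s_i\circ D_f=D_f$, in $s_iB_0$ we have $D'(E\tilde\Phi)=(s_if)\,E\tilde\Phi$.

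The operator $D'$ has finite $\alpha_i$-strings, so $D'(E\tilde\Phi)/E\tilde\Phi$ is defined on the facet between these alcoves. Take its coefficient of $p^n$. We see that the $p^n$-coefficients of $f$ and $s_if$ are the two expansions of one fraction. Its denominator is a finite product of factors $1-q^aY^{\alpha_i}$, and it is trivial for $n=0$.

For large $N$ put
$$\Delta_n=\prod_{\alpha\in R}\ \prod_{|a|\le N}\vartheta(q^aY^\alpha;w)^N,$$
multiplied by the power of $Y^{-\Lambda_0}$ that makes it $W'$-invariant. The product $\Theta_n$ of $\Delta_n$ with the $p^n$-coefficient of $f_\Lambda$ is then $s_i$-invariant for every $i$.

For $n=0$ no denominator is needed, and our normalization gives $m_\Lambda$. ∎

### End of the proof of Theorem 1.1

For $i=1,\dots,r$ put
$$\varepsilon_i=f_{\Lambda_i}/f_{\Lambda_0}^{a_i}=Y^{-\omega_i}+\cdots.$$
By Proposition 5.2 it is regular at $\kappa=1$, and its value there has property 3.

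For $j\ne0$, the series $Y^{\Lambda_0}f_{\Lambda_0}$ lies in $\mathcal P_j$ and has lowest term $1$, so it is invertible in $\mathcal P_j$. Hence $\varepsilon_i\in\mathcal P_j$, and $D_{\varepsilon_i}$ is $W$-invariant.

Its support is a $W$-stable subset of $-\omega_i+Q'_+$. Therefore it has finitely many terms at each order in $w$.

The operator
$$\Gamma^{-1}D_{\varepsilon_i}\Gamma=(\Gamma^{-1}\tilde U)\,\varepsilon_i(T)\,(\Gamma^{-1}\tilde U)^{-1}$$
is regular at $\kappa=1$. Let $H_i$ be its value there, and specialize $\varepsilon_i$ at $\kappa=1$ as well.

The series $\Gamma$ is a $W$-invariant series in $w$ with elliptic coefficients. So $H_i$ is $W$-invariant, has elliptic coefficients, and is finite at each order in $w$. The $H_i$ commute, and their lowest terms $T_{-\omega_i}$ are algebraically independent. This is part 2.

By construction $H_i\Psi^{st}=\varepsilon_i\Psi^{st}$. The second equation of part 4 follows from part 1. ∎

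## 6. Root system $A_{N-1}$ and Macdonald theory.

Let $R=A_{N-1}$, with coordinates $X_1,\dots,X_N$. For $I\subset\{1,\dots,N\}$ let $T_I$ multiply $X_a$ by $q$ for each $a\in I$.

**Proposition 6.1.** *Up to a constant factor, $H_{i,0}$ is conjugate to the elliptic Ruijsenaars operator*
$$\sum_{|I|=i}\ \prod_{a\in I,\ b\notin I}\frac{\vartheta(tX_a/X_b;p)}{\vartheta(X_a/X_b;p)}\;T_I.$$

*Proof.* The weight $\omega_i$ is minuscule. So the invariant operator $H_{i,0}$ is the twisted orbit sum of $T_{-\omega_i}$:
$$H_{i,0}=\sum_{|I|=i}\ \prod_{a<b,\ a\notin I,\ b\in I}\mathbf b(X_a/X_b)\;T_I,\qquad \mathbf b(z)=\frac{\vartheta(z/t;p)\,\vartheta(tz/q;p)}{\vartheta(z;p)\,\vartheta(z/q;p)}.$$
Conjugate by $\prod_{a<b}\gamma(X_a/X_b)$, where $\gamma(qz)/\gamma(z)=t^{1/2}\vartheta(z;p)/\vartheta(tz;p)$. This gives the stated operator times $t^{-i(N-i)/2}$. ∎

Thus at $w=0$ the function $\Psi^{st}$ is, up to this gauge, an eigenfunction of the elliptic Ruijsenaars system. The operators $H_i(\lambda;0,p)$ form the dual system. At $p=w=0$ we recover the Macdonald operators and their symmetric eigenfunction.

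**Remark.** If $t=q^{-k}$ with $k\in\mathbb Z_+$, then $\rho_j=0$ for $j>k$. For $p=w=0$, the gauge $\gamma_a$ in the proof of Proposition 3.2 turns (3-1) into the conditions
$$\Psi(x+j\hbar\alpha/2)=\Psi(x-j\hbar\alpha/2)\quad\text{on }(\alpha,x)=0,\qquad j=1,\dots,k.$$
These are the conditions (5-4) of [ES], with the two variables interchanged. In this sense Theorem 1.2 is the double elliptic form of their Theorem 5.6.

## Appendix. Example: $\mathfrak g=\mathfrak{sl}_2$.

Write $X=X^{\alpha_1}$ and $Y=Y^{\alpha_1}$. We have $\rho_1=(1-t)(1-q/t)/(1-q)$. We compute the coefficient of $Xw$ in $\log\mathcal F$ in two ways.

*From the conditions in $x$.* Put $c=\kappa'/(1-\kappa')$. Modulo $p$,
$$u_{\alpha_1}=\rho_1\Big(\frac1{1-X/q}+c\Big),\qquad u_{\alpha_0}=\rho_1\Big(\frac1{1-\kappa/qX}+c\Big),$$
$$u_{\delta'}=\rho_1^2\Big(\frac1{1-\kappa}+c\Big)\Big(\frac1{1-X/q}+\frac1{1-\kappa/qX}\Big)+\text{const}.$$
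The coefficient of $X$ in $u_{\delta'}-u_{\alpha_0}u_{\alpha_1}$ is
$$\rho_1^2\,\frac{q^{-1}-q}{1-\kappa}.$$
The parameter $\kappa'$ cancels. The pole at $\kappa=1$ is the first contribution to $\mathcal W$.

*From the conditions in $\lambda$.* The coefficient of $X$ in $\iota F$ is
$$\rho_1\prod_{l\ge1}b_2(qw^l)\ \sum_{n\in\mathbb Z}\frac{\kappa^n}{1-Yw^n/q}.$$
The constant term in $Y$ of the sum is $1/(1-\kappa)$. Also
$$b_2(qw)=1+\rho_1(q^{-1}-q)\,w+O(w^2).$$
So the coefficient of $Xw$ is again $\rho_1^2(q^{-1}-q)/(1-\kappa)$, as (4-1) requires.
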